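\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lem}{Lemma}
\newtheorem{thm}[lem]{Theorem}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\K}{\mathsf{K}}

\begin{document}
\title{Finite-time blow-up for Kirchhoff equations\\ with generic nonlinearity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Kirchhoff equation describes a string whose tension depends on its total stretching. The question whether its smooth solutions exist for all time goes back to Bernstein (1940). We study the equation with fixed ends, no external force, and a smooth positive tension law. We prove that, for an open and dense set of laws, there are smooth initial data whose solution blows up in finite time. This set contains increasing laws arbitrarily close in $C^\infty$ to Kirchhoff's affine law. The affine law itself remains undecided. We first reduce the equation to a finite window of modes, with linear estimates for all other modes. Then we steer the slow variables of this window so that it moves to infinite frequency in finite time.
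\end{abstract}

\noindent\emph{Keywords:} Kirchhoff equation, blow-up, normal form, adiabatic invariant, energy cascade

\section{Introduction}\label{sec:intro}

A vibrating string is longer than a string at rest, so its tension rises with the amplitude. Kirchhoff \cite{K} modeled this effect by a wave equation whose speed depends on one integral of the solution. The model is among the simplest quasilinear hyperbolic equations, and it has a conserved energy. However, the energy is too weak to continue a solution.

Bernstein \cite{Be} proved local existence for data of finite smoothness and global existence for analytic data. Global existence is also known for quasi-analytic data \cite{N}, for data with very large spectral gaps \cite{Ma}, for small localized data on the line \cite{GH}, and for one special family of tension laws \cite{P}. For general smooth data the question has been a central open problem of the subject. Normal forms give long but finite existence times for small data \cite{BH}, and they reveal chaotic exchanges of small amounts of energy \cite{BGGH}. The closest work is that of Ghisi and Gobbino \cite{GG}. They show that a heteroclinic connection between two single-mode oscillations, if one exists, leads to blow-up under a suitable external force.

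We prove in this paper that global existence fails, without any force, for a generic tension law. We know of no earlier unforced example with a smooth positive law, although we have not been able to survey the most recent work on the program of \cite{GG}. That route cannot give our result, because for an increasing law no exponentially converging connection between single modes exists (Section~\ref{sec:out}).

Our setting resembles that of Sieber's treatment of semiconductor lasers \cite{S}. There a wave field obeys a linear equation $\dot E=H(n)E$, and it acts on the finite-dimensional coefficient $n$ through a quadratic form. One tunes $n$ so that finitely many modes are critical, controls the others by linear estimates, and is left with ordinary differential equations. In addition, all future inputs are stored in the initial value. The Kirchhoff equation has the same linear structure, and we also reduce it to finitely many modes. Since there is no dissipation, we use adiabatic invariants and a fixed point argument where \cite{S} has a spectral gap and an attracting manifold. The critical modes then change infinitely often.

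We use several ideas from elsewhere. Parametric amplification of small high modes underlies the linear counterexamples of \cite{CDS}. Generations of modes appear in the cascade of \cite{CKSTT}. Many auxiliary rotations are used to make a small bump act rarely in the construction of Herman, Marco and Sauzin \cite{MS}. Our gluing of long flights is a form of the anti-integrable limit \cite{AA,BM}.

The paper is organized as follows. Section~\ref{sec:model} introduces the equation, and Section~\ref{sec:nt} summarizes the result and the method. Section~\ref{sec:window} studies the finite window of modes. Section~\ref{sec:passive} estimates the remaining modes. Section~\ref{sec:main} constructs the solution, and Section~\ref{sec:out} discusses extensions and limits.

\section{The Kirchhoff equation}\label{sec:model}

The displacement $u(t,x)$, $x\in[0,\pi]$, satisfies
\begin{equation}\label{kirch}
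u_{tt}=m\Bigl(\int_0^\pi u_x^2\,dx\Bigr)u_{xx},\qquad u(t,0)=u(t,\pi)=0 .
\end{equation}
The law $m$ belongs to the set $\mathcal M$ of positive $C^\infty$ functions on $[0,\infty)$. We give $\mathcal M$ the topology of locally uniform convergence of all derivatives.

Let $u_k$ be the coefficients of $u$ in the orthonormal sine basis, and put $q_k=ku_k$, $p_k=\dot u_k$. Then \eqref{kirch} reads
\begin{equation}\label{modes}
\dot q_k=kp_k,\qquad \dot p_k=-kc\,q_k,\qquad c=m(\sigma),\qquad \sigma=\sum_kq_k^2 .
\end{equation}
The energy $\mathcal H=\sum p_k^2+\int_0^\sigma m$ is conserved. We write $z_k=q_k-\ii p_k$ and $\|z\|_s^2=\sum k^{2s}|z_k|^2$. This is the norm of $(u,u_t)$ in $H^{1+s}\times H^s$. A state is \emph{smooth} if all these norms are finite. Smooth states have unique local smooth solutions, which depend continuously on the data and continue as long as $\|z\|_{1/2}$ is bounded \cite{AP}.

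We use two further properties of \eqref{modes}. A mode that vanishes initially vanishes for all time. Changing the sign of any single mode maps solutions to solutions.

\paragraph*{Physical background of the model}
The quantity $\sigma$ is proportional to the extra length of the string, and $m(\sigma)$ is its tension. Hooke's law gives $m(\sigma)=1+\sigma$. For a real material $m$ is increasing, but it is known only approximately. It is therefore natural to ask what happens for increasing laws close to the affine one.

\section{Non-technical overview}\label{sec:nt}

\subsection{The result}
Every nonempty open subset of $\mathcal M$ contains a nonempty open set of laws for which \eqref{kirch} has a smooth solution that ceases to exist at a finite time. The energy can be arbitrarily small, and every norm $\|z\|_s$ with $s>0$ tends to infinity. This is Theorem~\ref{thm}.

\subsection{Introduction of small parameters}
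We work at a small energy, where the given law produces a nearly integrable motion. We add to the law a very small step, placed just below the largest value of $\sigma$ that this energy allows. The solution reaches the step only when all modes of appreciable size are near a turning point together. We call such an event a \emph{collision}, and the interval between two collisions a \emph{flight}. With many modes, flights can be very long.

We excite only a sparse set of modes, arranged in \emph{generations}. Each generation has $d$ modes and oscillates $R$ times faster than the previous one. At any time, two or three generations form the \emph{window}. All other modes are \emph{passive}.

\subsection{Steering the window}
A collision changes the mode energies slightly, by an amount that depends invertibly on the phases. In a long flight, a slight change of the energies changes the phases by many turns. Hence we can prescribe the phases at every collision and move the energies along a chosen path. This is how a \emph{transfer phase} passes the energy from one generation to the next.

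This method fails for modes of extremely small amplitude, which obey linear equations. For these we choose the flight times so that every collision amplifies the next generation and damps the previous one. This is a \emph{waiting phase}.

\subsection{Passage to infinite frequency}
Stage $g$ consists of a waiting phase with $N_g=N_02^g$ flights, followed by a transfer from generation $g$ to generation $g+1$. Because $N_g$ grows quickly, future generations can start superpolynomially small, and the energy left behind is summable. Stage $g$ takes a time of order $(2/R)^g$, so the total time is finite.

\section{The window system --- flights and collisions}\label{sec:window}

Fix $m_0\in\mathcal M$ and an integer $r\ge1$. After a small perturbation and a rescaling of time we may assume $m_0(0)=1$ and $\mu:=m_0'(0)\ne0$. For small $\delta>0$ put
\begin{gather*}
\rho=\delta^a,\qquad \eps=\rho^2,\qquad \eta=\eps^{2r+10},\qquad e_*=\eta^{10},\\
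T_1=\eta^{-2},\qquad T_2=\eta^{-12},\qquad t_0=\delta^{9/20},\qquad R=\delta^{-2/5}+O(1).
\end{gather*}
The precise value of $R$ is fixed in Lemma~\ref{arith}.

The symbol $O_*(X)$ means $O(\delta^{-\kappa}X)$ with an absolute exponent $\kappa$. Only finitely many such exponents occur, and the constant $a$ is chosen much larger than all of them. Next we choose $d\ge4$ with $T_2^{-1/(d-2)}\ge\delta^{1/5}$, and then a large order of expansion $N$. Constants $C$ may depend on $m_0,a,r,d,N$, and $o(1)$ refers to $\delta\to0$. Constants $C_\delta$ may also depend on $\delta$. The integers $N_0$ and $k_0$ are chosen last and large.

Let $\chi$ be smooth and nondecreasing, with $\chi=0$ on $(-\infty,-1]$ and $\chi=1$ on $[-\frac12,\infty)$. We consider the laws that satisfy
\begin{equation}\label{law}
m(\eps\sigma)=m_0(\eps\sigma)+b(\sigma)+\psi(\sigma),\qquad
b(\sigma)=\eta\,\chi\Bigl(\frac{\sigma-1}{\delta}\Bigr),
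\end{equation}
with $\|\psi\|_{C^{N+2}[0,2]}<\eta^{200}$. We replace $z$ by $\sqrt\eps\,z$, so that $c$ is now given by \eqref{law}. We work on the energy level $\mathcal H=h:=\int_0^1c\,d\sigma=1+O(\eps)$. On this level $\sigma\le1$.

Put $\xi_i=2^{(i-1)/(d-1)}$ for $1\le i\le d-1$, and $\xi_d=\pi/2$. These numbers lie in $[1,2)$ and are rationally independent. Generation $g\ge1$ consists of the $d$ modes whose wave numbers are the integers nearest to $k_0R^g\xi_i$. All other modes are zero.

In stage $g$ we measure time in units of $(k_0R^g)^{-1}$. Generation $g+\nu$ then has the frequencies $\gamma_i=R^\nu\xi_i$, up to a relative error $O(1/k_0)$. The window consists of at most three of the generations $g-1,g,g+1$. Throughout this section we assume
\begin{equation}\label{small}
\sum_{\text{passive}}(1+\gamma_i)^{N+3}|z_i|^2\le s_0 ,
\end{equation}
where $s_0>0$ is sufficiently small, depending on $\delta$. Distances between vectors are taken in the maximum norm.

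\begin{lem}[Choice of windings]\label{arith}\
\begin{enumerate}
\item[(a)] For $T\in\{T_1,T_2\}$ there is $n=n(T)\in\Z^{d-1}$ with $T/C\le n_1\le T$ and $|n_i-n_1\xi_i|\le1$, and with the following property. If $0\le s\le1$ and $sn$ is within $\delta^{1/4}$ of a point of $\Z^{d-1}$, then this point is $0$ or $n$.
\item[(b)] Let $\alpha=\xi/(d\xi_d)\in\R^d$. We can choose $R$ so that the points $\beta\,(\alpha/R,R\alpha)$, with integers $0\le\beta\le CR$, are $\frac1{100}$-dense in $\R^{2d}/\Z^{2d}$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Choose $n$ with $1\le n_1\le T$ so as to minimize $\Delta=\max_i|n_i-n_1\xi_i|$. Dirichlet's theorem gives $\Delta\le CT^{-1/(d-2)}$. The numbers $\xi_1,\dots,\xi_{d-1}$ are a basis of a real number field, so Perron's theorem gives $\Delta\ge n_1^{-1/(d-2)}/C$; see \cite{Ca} for both results. Hence $n_1\ge T/C$ and $\Delta\ge10\,\delta^{1/4}$.

Suppose $|sn-n'|\le\Delta/10$ for an integer vector $n'\ne0,n$. Replacing $(s,n')$ by $(1-s,n-n')$ if necessary, we have $s\le\frac12$. If $n_1'=0$, then $|sn|<\frac12$ and $n'=0$. Thus $1\le n_1'\le T$. But $|n_i'-n_1'\xi_i|\le\Delta/10+\Delta/2+2\Delta/10<\Delta$, which contradicts minimality.

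(b) The flow $s\mapsto s\alpha$ on $\R^d/\Z^d$ is minimal. So, for each accuracy, all orbit segments of some fixed length are dense to that accuracy. Fix $\alpha'$ and $L$ such that $0,\alpha',\dots,L\alpha'$ are $\frac1{400}$-dense. Choose $R=\delta^{-2/5}+O(1)$ with $R\alpha$ within $1/(400L)$ of $\alpha'$.

Given a target $(x,x')$, choose $s\in[0,C]$ with $s\alpha$ within $\frac1{400}$ of $x$. Each of the integers $\beta=\lfloor Rs\rfloor,\dots,\lfloor Rs\rfloor+L$ puts $\beta\alpha/R$ within $\frac1{100}$ of $x$. One of them also puts $\beta R\alpha$ within $\frac1{200}$ of $x'$.
\end{proof}

\begin{lem}[Normal form]\label{nf}
On the window there are coordinates $w_i=\sqrt{E_i}\,e^{\ii\theta_i}$ with $|w_i-z_i|=O_*(\eps|z_i|)$, and there is a polynomial
\begin{equation}\label{Z}
Z(E)=\sum E_i+\frac{\mu\eps}{16}\Bigl[2\Bigl(\sum E_i\Bigr)^2+\sum E_i^2\Bigr]+O_*(\eps^2),
\end{equation}
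with the remainder estimated in $C^3$ on bounded sets, such that the following holds. With $\omega_i=\gamma_i\,\partial Z/\partial E_i$, solutions satisfy
\begin{equation}\label{nfeq}
\frac{d}{dt}\log w_i=\ii\omega_i(E)+b(\sigma)\bigl[\ii\gamma_ie^{-\ii\theta_i}\cos\theta_i+O_*(\eps)\bigr]+O(\eta^{100}).
\end{equation}
Where $b=0$ we have $\mathcal H=Z(E)+O(\eta^{100})$. The coordinates commute with sign changes of single modes. On the subspace where one generation vanishes, they agree with the coordinates of the smaller window.
\end{lem}

\begin{proof}
Consider first the window alone, with the exact frequencies $\gamma_i$ and the law $m_0$. Its energy is $\sum|z_i|^2+\frac12\mu\eps\sigma^2+O(\eps^2)$. For integer vectors with $0<|\mathbf k|\le2N+2$ we have $|\mathbf k\cdot\gamma|\ge1/(CR)$. Indeed, the highest generation on which $\mathbf k$ does not vanish dominates the sum.

We perform $N$ steps of the Birkhoff procedure \cite{AKN}, with generating functions of zero mean. The Poisson bracket costs a factor $CR$, and so does each division by $\mathbf k\cdot\gamma$. Each step therefore gains a factor $C\eps R^2$, and the remainder is $O(\eta^{100})$ for large $N$. Averaging $\sigma^2$ over the angles gives \eqref{Z}.

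The procedure commutes with sign changes and with restriction to fewer generations. In particular, the $i$-th component of every vector field that occurs is odd in $w_i$. Its bounds therefore carry a factor $|w_i|$.

The full equation for $z_i$ contains the additional term $\ii\gamma_ib\,q_i$, which gives the bracket in \eqref{nfeq}. The terms due to $\psi$, the passive modes, and the rounding of frequencies are $O(\eta^{100}|w_i|)$, provided $s_0$ and $1/k_0$ are small.
\end{proof}

On our energy level the lemma gives
\begin{equation}\label{depth}
\sum E_i=1+O_*(\eps),\qquad 1-\sigma=\sum E_i\sin^2\theta_i+O_*(\eps).
\end{equation}

In each flight one generation of the window, $g$ or $g+1$, is \emph{leading}. Its energies are at least $1/(3d)$. Its first $d-1$ modes are the \emph{guards}, and its first mode is the \emph{reference mode}, which we denote by the index $o$. Let $\Sigma^\pm$ be the sections $\{\mathcal H=h,\ \theta_o=\pm t_0\bmod\pi\}$. On them we use the reduced angles
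\[
\ph_i=\theta_i\mp t_0\,\omega_i/\omega_o\pmod\pi,\qquad\text{so that }\ph_o=0 .
\]
A flight with winding $n=n(T)$ starts on $\Sigma^+$ and ends when $\theta_o$ has increased by $\pi n_1-2t_0$. Its \emph{phase advance} is the vector $\Theta_i=\pi n_1\omega_i/\omega_o$.

\begin{lem}[Twist]\label{twist}
Let $S$ be the leading generation, or both generations $g$ and $g+1$. Set the energies outside $S$ to zero and restrict to $Z=h$. Put
\[
v_i=\frac{8}{\mu\eps}\Bigl(\frac{\gamma_o\Theta_i}{\gamma_i\pi n_1}-1\Bigr),\qquad i\in S\setminus\{o\}.
\]
\begin{enumerate}
\item[(a)] We have $v_i=E_i-E_o+O_*(\eps)$ in $C^2$. For $|v|\le2$, the energies are a function $\mathcal E(\Theta)$ with $|D\mathcal E|=O_*(1/(\eps T))$.
\item[(b)] Let $S$ be generation $g$, and let $l$ belong to generation $g\pm1$. Then $\Theta_l$ is a function $\Lambda_l$ of $(\Theta_i)_{i\in S\setminus\{o\}}$, and
\[
\frac{\partial\Lambda_l}{\partial\Theta_i}=\frac{\gamma_l}{d\gamma_i}+O_*(\eps),\qquad |D^2\Lambda_l|=O_*(1/T).
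\]
\end{enumerate}
\end{lem}

\begin{proof}
Write $Y_i=\partial Z/\partial E_i=1+\frac18\mu\eps(2\sum E+E_i)+O_*(\eps^2)$. Then $v_i=\frac8{\mu\eps}(Y_i/Y_o-1)$. The level $Z=h$ is $O_*(\eps)$-close in $C^2$ to the hyperplane $\sum E_i=1$, on which the differences $E_i-E_o$ are coordinates. Here we allow negative energies, since $Z$ is a polynomial. This proves (a).

For (b), let $\bar Y$ be the mean of the $Y_i$ over $S$. Then
\[
\Lambda_l=\gamma_l\,\frac{Y_l}{\bar Y}\cdot\frac1d\sum_{i\in S}\frac{\Theta_i}{\gamma_i}.
\]
As a function of $v$, the quotient $Y_l/\bar Y$ equals $1-\mu\eps/(8d)+O_*(\eps^2)$ in $C^2$. The map $\Theta\mapsto v$ is affine with derivative $O_*(1/(\eps T))$, and both estimates follow.
\end{proof}

\begin{lem}[Flights]\label{flight}
Suppose that, at the start of a flight, the guards satisfy $|\ph_i|\le\rho$ and $|\Theta_i-\pi n_i|\le2\sqrt\rho$. Then $b=0$ throughout the flight. For every mode of the window, $\log E_i$ changes by $O(\eta^{50})$ and $\ph_i$ increases by $\Theta_i+O(\eta^{50})$.
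\end{lem}

\begin{proof}
The flight lasts at most $CT_2$. As long as $b=0$, integrating \eqref{nfeq} shows that the energies are constant and the angles move linearly, up to the stated errors. The angles of the guards therefore stay within $C\sqrt\rho$ of the line through $0$ and $\pi n$, while $\theta_o\in[t_0,\pi n_1-t_0]$.

By Lemma~\ref{arith}(a), they keep a distance of at least $t_0/2$ from $\pi\Z^{d-1}$. Now \eqref{depth} gives $1-\sigma\ge\delta^{9/10}/C$, which is much larger than $\delta$. Thus $b$ remains zero.
\end{proof}

We describe a collision backward in time. It starts from a state on $\Sigma^+$ and ends on the section $\Sigma^-$ of the previous flight. We mark quantities at that end by a superscript minus. The previous reference mode $o^-$ may differ from $o$.

\begin{lem}[Collisions]\label{coll}
Let $S$ be generation $g$, or both generations $g$ and $g+1$. Suppose $S$ contains the leading generations of the two adjacent flights, and that their energies are at least $1/(3d)$. Assume $|\ph_i|\le\rho$ on $S$, and $E_l\le Ce_*$ for the other modes of the window.
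\begin{enumerate}
\item[(a)] For $i\in S$ we have $\ph_i^-=O_*(\rho)$ and
\[
\log E_i-\log E_i^-=(\K\ph)_i+O_*(\eta\rho^2).
\]
The matrix $\K$ depends continuously on the energies. As a map from the components $i\ne o$ to the components $i\ne o^-$, it is invertible, with $|\K^{-1}|=O_*(1/\eta)$. For $l\notin S$, both $\log E_l$ and $\ph_l$ change by $o(1)$.
\item[(b)] Let $S$ be generation $g$, and put
\[
A=\int_{-t_0}^{t_0}\eta\,\chi\Bigl(-\delta^{-1}\sum_{i\in S}E_i\sin^2\gamma_it\Bigr)dt\asymp\eta\sqrt\delta .
\]
Then $\ph_i^--\ph_i=o(A)$ for $i\in S$. For $l\notin S$,
\begin{align*}
\log E_l-\log E_l^-&=A\gamma_l\,(\sin2\ph_l+o(1)),\\
\ph_l^--\ph_l&=A\gamma_l\,(\sin^2\ph_l+o(1)).
\end{align*}
\end{enumerate}
\end{lem}

\begin{proof}
\emph{(i) First-order formulas.} With a suitable origin of time, \eqref{nfeq} gives $\theta_i(t)=\ph_i+\gamma_it+O_*(\eps)$ during the collision. On this interval $|\gamma_it|\le CRt_0=o(1)$. By \eqref{depth}, $b=b_\ph(t)+O_*(\eta\eps)$, where
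\[
b_\ph(t)=\eta\,\chi\Bigl(-\delta^{-1}\sum_{i\in S}E_i\sin^2(\ph_i+\gamma_it)\Bigr).
\]
Put $\Gamma^2=\sum_SE_i\gamma_i^2$. The support of $b_\ph$ lies in $\Gamma^2t^2\le C\delta$, which is strictly inside the collision interval because $t_0\gg\sqrt\delta$. On this support, $|\gamma_it|\le C\delta^{1/10}$.

Integrating \eqref{nfeq}, we find that $\log E_i-\log E_i^-$ equals
\[
\mathcal K_i(\ph)=\gamma_i\int b_\ph\sin2(\ph_i+\gamma_it)\,dt
\]
up to $O_*(\eta\eps)$. If $o^-=o$, then with the same error
\[
\ph_i-\ph_i^-=D_i-\frac{\gamma_i}{\gamma_o}D_o,\qquad D_i=\gamma_i\int b_\ph\cos^2(\ph_i+\gamma_it)\,dt .
\]
Since $b_\ph=b_0+O_*(\eta\rho)$, these formulas give (b) and the last sentence of (a). The bound on $\ph_i^-$ follows from the formula for $\theta_i(t)$, whether or not $o^-=o$.

\emph{(ii) Linearization.} On $S$ we have $\mathcal K(0)=0$, because the integrand is odd. The second derivatives of $\mathcal K$ are $O_*(\eta)$. This gives the expansion in (a), with $\K=D\mathcal K(0)$. Translation of time shows that $\K\gamma=0$. Also $\sum_SE_i\mathcal K_i=0$, since its integrand is the derivative of a compactly supported function. Hence $\sum_SE_i(\K\ph)_i=0$.

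\emph{(iii) Invertibility.} Let $\vartheta$ satisfy $\sum_SE_i\gamma_i\vartheta_i=0$. Then
\[
(\K\vartheta)_i=2\gamma_i\vartheta_i\int b_0\cos2\gamma_it\,dt
-\frac{\gamma_i\eta}{\delta}\int\chi'\sin(2\gamma_it)\sum_{l\in S}E_l\vartheta_l\sin(2\gamma_lt)\,dt ,
\]
where $\chi'$ has the same argument as $\chi$ in $b_0$. In the last sum the terms linear in $t$ cancel. The sum is therefore $O(|\vartheta|\,\Gamma^2t^2R|t|)=O(|\vartheta|\,\delta^{11/10})$. With $A=\int b_0\,dt\asymp\eta\sqrt\delta/\Gamma$, we obtain
\[
(\K\vartheta)_i=2A\gamma_i\bigl(\vartheta_i+O(\delta^{1/5}|\vartheta|)\bigr).
\]
Thus $|\vartheta|=O_*(|\K\vartheta|/\eta)$.

Any $\ph$ with $\ph_o=0$ differs from such a vector $\vartheta$ by a multiple of $\gamma$, and $|\ph|\le CR|\vartheta|$. By (ii), the component $(\K\ph)_{o^-}$ is bounded by $C$ times the largest of the other components. This proves the bound on $\K^{-1}$.
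\end{proof}

\section{Asymptotic behavior of the linear part --- the passive modes}\label{sec:passive}

Once $c(t)$ is given, a mode of frequency $\gamma$ solves a linear equation. Let $\zeta(t)$ be a complex function with $|\zeta-\ii|\le\frac12$, and put
\[
y=\frac{p-\zeta q}{\sqrt{\im\zeta}},\qquad \mathcal R=\dot\zeta+\gamma(c+\zeta^2).
\]
Then $|y|\asymp|z|$, and a direct calculation gives
\begin{equation}\label{ric}
\Bigl|\frac d{dt}\log|y|\Bigr|\le C|\mathcal R| .
\end{equation}
All estimates of this section come from different choices of $\zeta$.

A \emph{segment} is a flight or a collision as in Lemmas~\ref{flight} and~\ref{coll}. It is a \emph{waiting segment} if generation $g$ leads, generations $g\pm1$ have energies at most $Ce_*$, and the winding is $n(T_1)$ in the case of a flight.

\begin{lem}[Growth of passive modes]\label{pass}\
\begin{enumerate}
\item[(a)] On any segment, $\log|z|$ changes by at most $C_\delta\min\{1,\gamma\}$.
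\item[(b)] For waiting segments there are choices of $\zeta$, depending only on the state of the window, such that $\log|y|$ changes by at most $\lambda_\nu$ in generation $g+\nu$, $|\nu|\ge2$. Here
\[
\lambda_\nu\le\eta\sqrt\delta\quad(\nu\ge2),\qquad \sum_{\nu\ge2}2^\nu\lambda_{-\nu}\le C\eta\sqrt\delta\,R^{-2}.
\]
For $\nu>J$, where $J$ is independent of $\delta$, generation $g-\nu$ has $\zeta=\ii$.
\end{enumerate}
\end{lem}

\begin{proof}
\emph{(i) General bound.} The choice $\zeta=\ii$ gives $|\mathcal R|\le\gamma$. The choice $\zeta=\ii\sqrt c$ gives $|\mathcal R|\le|\dot c|$, which is at most $C_\delta$ under \eqref{small}. This proves (a).

By continuation, the solution therefore exists on the whole segment and satisfies \eqref{small} there, provided \eqref{small} holds with $s_0/C_\delta$ at the state from which the segment is followed.

\emph{(ii) Very low modes.} Choose $J$ independent of $\delta$ with $R^{-J}\le\eta^4$. For $\nu>J$, the choice $\zeta=\ii$ gives $\lambda_{-\nu}=CT_1R^{-\nu}$. These terms contribute $O(\eta^2)$ to the sum in (b).

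\emph{(iii) The other low modes.} Let $2\le\nu\le J$, so that $\gamma\le CR^{-2}$. On a waiting segment, $c=1+P+b+O_*(e_*)$. Here $P=O_*(\eps)$ is a polynomial of bounded degree in the variables $w_i,\bar w_i$ of generation $g$. Let $\omega$ be the frequency vector of this generation with all other energies set to zero.

Starting from $\tilde\zeta=0$, iterate $N$ times the map
\[
\tilde\zeta\mapsto-\gamma\,(\omega\cdot\partial_\theta+2\ii\gamma)^{-1}(P+\tilde\zeta^2).
\]
Only boundedly many harmonics $\mathbf k$ occur. On them the multiplier $\gamma/(\mathbf k\cdot\omega+2\gamma)$ is bounded, together with its derivatives in $E$. For $\mathbf k=0$ it equals $\frac12$, and for $\mathbf k\ne0$ we use the rational independence of $\xi$. Each step gains a factor $\sqrt\eps$, and the result is $O_*(\eps)$ in $C^1$.

For $\zeta=\ii+\tilde\zeta$, equation \eqref{nfeq} now gives
\[
\mathcal R=O_*(e_*)+b\,\bigl(\gamma+O_*(\eps)\bigr).
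\]
Integration yields $\lambda_{-\nu}\le C\eta\sqrt\delta\,R^{-2}$.

\emph{(iv) High modes.} We claim that $|\partial_t^nc|\le C\delta^{-n/2}$ for $n\le N+1$ on a waiting segment. Suppose this holds for the orders below $n$. The equations $\dot q_i=\gamma_ip_i$, $\dot p_i=-\gamma_icq_i$ then give, for $2\le k\le n$,
\[
|\partial_t^k\sigma|\le C\sum_i\gamma_i^2(\gamma_i+\delta^{-1/2})^{k-2}|z_i|^2\le C\delta^{-(k-2)/2}.
\]
Moreover $|\dot\sigma|\le C|p|$, and conservation of energy gives $|p|\le C\sqrt\delta$ wherever $\sigma\ge1-\delta$. The chain rule applied to \eqref{law} proves the claim.

Now let $\gamma\ge R^2/2$, so that $\gamma\sqrt\delta\ge\delta^{-3/10}/C$. Put $\zeta_0=\ii\sqrt c$ and $\zeta_{n+1}=\ii(c+\dot\zeta_n/\gamma)^{1/2}$. Each step gains a factor $C/(\gamma\sqrt\delta)$. For $\zeta=\zeta_N$ and large $N$ we get $\mathcal R=\dot\zeta_N-\dot\zeta_{N-1}=O(\eta^{100})$.

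The function $\zeta_N$ is determined by finitely many derivatives of $c$, and hence by the state. We define $\zeta$ by evaluating it with the passive modes set to zero. For small $s_0$ this changes its values at the ends of the segment by $O(\eta^{100})$, uniformly in $\gamma$. Thus $\lambda_\nu=O(\eta^{50})$.
\end{proof}

\section{Existence and properties of the blow-up solution}\label{sec:main}

\begin{thm}[Blow-up]\label{thm}
Let $\mathcal U\subset\mathcal M$ be open and nonempty, and let $h_0>0$. There is a nonempty open set $\mathcal V\subset\mathcal U$ such that, for every $m\in\mathcal V$, equation \eqref{kirch} has a smooth solution on a finite interval $[0,T_*)$ with the following properties.
\begin{enumerate}
\item[(i)] \emph{(Small energy)} Its energy is less than $h_0$.
\item[(ii)] \emph{(Blow-up)} For every $s>0$, $\|z(t)\|_s\to\infty$ as $t\to T_*$.
\item[(iii)] \emph{(No continuation)} The pair $(u,u_t)$ has no limit in $H^1\times L^2$ as $t\to T_*$.
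\end{enumerate}
If $\mathcal U$ contains a law with $m'>0$, then so does $\mathcal V$.
\end{thm}

\emph{Remark:} Taking the union of the sets $\mathcal V$ shows that blow-up occurs for an open and dense set of laws. By Baire's theorem, a generic law has blow-up solutions of arbitrarily small energy.

\begin{proof}
Choose $m_0\in\mathcal U$ with $m_0'(0)\ne0$, and with $m_0'>0$ if possible. Choose $r$ so that $\mathcal U$ contains all laws that are $C^r$-close to $m_0$ on some compact interval. In the original variable, the step in \eqref{law} has $C^r$ norm at most $C\eta(\eps\delta)^{-r}=o(1)$, and it is nondecreasing. So for small $\delta$ the laws \eqref{law} in $\mathcal U$ form a nonempty open set $\mathcal V$, which has the last property of the theorem. Our solution will have the energy $\eps h<h_0$ in the original variables.

\medskip\noindent\emph{The itinerary}\\
We number all flights consecutively by $j\ge1$. Each flight receives a set of \emph{controlled} modes, target energies $P_j$ for them, and an integer vector $n_j$ of windings.

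\emph{Transfer phase of stage $g$.} The window consists of generations $g$ and $g+1$, and both are controlled. Let $P^{\rm mid}$ be the point with $v=0$ in Lemma~\ref{twist}. Its entries are $1/(2d)+O_*(\eps)$.

In the first half of the transfer, generation $g$ leads. We move the energies of generation $g+1$ linearly from $e_*$ to their values at $P^{\rm mid}$. The energies of generation $g$ are determined by $Z=h$ and by $v_i=0$ within that generation. By Lemma~\ref{twist}(a), this is a $C^1$-small perturbation of a regular linear system, so it defines a smooth path. In the second half the two generations exchange roles, and the energies of generation $g$ move linearly from their values at $P^{\rm mid}$ down to $e_*$.

We choose targets $P_j$ along this path, including its ends, such that the logarithms of consecutive entries differ by at most $\eta\rho^2$. This takes at most $C_\delta$ flights. The guards receive the windings $n(T_2)$. Every other mode receives the integer nearest to $\Theta_i(P_j)/\pi$.

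\emph{Waiting phase of stage $g$.} There are $N_g=N_02^g$ flights. Generation $g$ leads and is controlled. Its target $P^{\rm w}$ is the point with $v=0$ for one generation. On that generation it differs from the adjacent transfer targets by $O(e_*)$. The window also contains the \emph{rising} generation $g+1$ and, if $g>1$, the \emph{falling} generation $g-1$.

The guards receive the windings $n(T_1)$. The $d$-th mode receives the integer nearest to $\Theta_d(P^{\rm w})/\pi$, plus an integer $\beta_j\in[0,CR]$ that we choose now.

Let $A_0\asymp\eta\sqrt\delta$ be the value of $A$ at $P^{\rm w}$. For a rising or falling mode $l$, put
\[
F_l(x)=x+A_0\gamma_l\sin^2x .
\]
We define nominal angles $x_{l,j}$. At the first flight of the phase, let $x_{l,j}=\pi/4$ for rising modes and $x_{l,j}=-\pi/4$ for falling modes. Then define
\begin{equation}\label{nominal}
F_l(x_{l,j+1})=x_{l,j}+\Lambda_l(\pi n_j)\pmod\pi .
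\end{equation}
By Lemma~\ref{twist}(b), the choice of $\beta_j$ shifts $\Lambda_l(\pi n_j)$ by $\pi\beta_j\gamma_l/(d\xi_d)+O_*(\eps)$. By Lemma~\ref{arith}(b), we can choose $\beta_j$ so that every $x_{l,j+1}$ again lies within $\frac1{20}$ of its initial value $\pm\pi/4$.

In both phases, $\pi n_j$ is within $CR$ of $\Theta(P_j)$. Also $T_1=T_2e_*=\eta^{-2}$. Hence Lemma~\ref{twist}(a) shows that $|\Theta-\pi n_j|\le3$ implies
\begin{equation}\label{target}
|\log\mathcal E_i(\Theta)-\log P_{j,i}|=O_*(\eta^2/\eps)\le\eta\rho^2 .
\end{equation}

\medskip\noindent\emph{The unknowns}\\
We look for the state $X_j\in\Sigma^+$ at the start of each flight. Its coordinates and their ranges are as follows.

\emph{Controlled modes $i\ne o$.} The coordinates are $\Theta_i$ and $\ph_i$, and the energies are $E_i=\mathcal E_i(\Theta)$. We require
\[
|\Theta_i-\pi n_{j,i}|\le\sqrt\rho\ \text{ (guards)},\qquad |\Theta_i-\pi n_{j,i}|\le3\ \text{ (others)},\qquad|\ph_i|\le\rho .
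\]
There are two exceptions. At $j=1$ we fix $\ph_i=0$. At the first flight of a transfer, generation $g+1$ has $|\ph_i-\pi/4|\le\frac12$.

\emph{Rising and falling modes.} Let $L_l$ be the derivative of $\Lambda_l$ at $\Theta(P^{\rm w})$. It is a linear form in the controlled angles, of norm $O(\gamma_l)$. The coordinates are $\log E_l$ and $\hat\ph_l=\ph_l-L_l\ph$. We require
\begin{equation}\label{tiny}
|\hat\ph_l-x_{l,j}|\le\tfrac1{20},\qquad
\tfrac12A_0\gamma_l\tau-1\le\log\frac{e_*}{E_l}\le2A_0\gamma_l\tau+1 .
\end{equation}
Here $\tau$ counts the flights up to the last one of the phase for a rising mode, and from the first one for a falling mode. At the opposite end, where $\tau=N_g-1$, we fix $\hat\ph_l=x_{l,j}$.

\emph{Passive modes.} In waiting phases the coordinate is $y$ from Lemma~\ref{pass}(b), and in transfers it is $z$. It ranges over a disc, whose radius we define recursively.

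A falling mode of stage $g$ leaves the window with $|z|\le C\exp(-A_0N_g/(4R))$, by \eqref{tiny}. Starting from this bound, we multiply by the growth factor of Lemma~\ref{pass} for each later segment. We also multiply by $C$ at each change between two different coordinates. Similarly, a rising mode enters the window with $|z|\le C\exp(-A_0RN_g/4)$, and we apply the same factors backward in time.

For the falling mode, the logarithms of these factors add up to at most
\[
2\sum_{\nu\ge2}\lambda_{-\nu}N_{g-1+\nu}+C_\delta\le CA_0R^{-2}N_g+C_\delta .
\]
For the rising mode they add up to at most $CA_0N_g+C_\delta g$. In both cases this is a small fraction of the available exponent. Thus all radii belonging to generation $g$ are at most
\begin{equation}\label{radii}
C_\delta^{\,g}\exp(-N_02^g/C_\delta).
\end{equation}
We fix $N_0$ so large that \eqref{small} holds along all segments. We may also assume that \eqref{small} covers a generation at the flight where it enters or leaves the window.

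\emph{The reference mode.} We have $\theta_o=t_0$, and $E_o$ is determined by $\mathcal H=h$. This is possible because $\partial\mathcal H/\partial E_o=1+o(1)$ at fixed values of the other coordinates. The result differs from $\mathcal E_o(\Theta)$ by $O(e_*)$ in a waiting phase and by $O(\eta^{100})$ in a transfer. Consequently the true phase advances differ from $\Theta_i$ and $\Lambda_l(\Theta)$ by $O(\eta^7)$.

Let $\mathcal X$ be the product of all these intervals and discs. It is convex, and it is compact in the product topology. By \eqref{radii}, each $X_j$ is a smooth state and depends continuously on the point of $\mathcal X$ in every norm $\|\cdot\|_s$.

\medskip\noindent\emph{The matching equations}\\
Follow $X_j$ forward through its flight to a state $X_j^{\rm end}$. Follow $X_{j+1}$ backward through the preceding collision to a state $X_{j+1}^-$. Lemmas~\ref{flight} and~\ref{coll} apply, and both states lie on the same section $\Sigma^-$.

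We require that they agree in all coordinates except $E_o$, with angles taken modulo $\pi$. Where the window changes, we compare them in the normal form of the two generations common to both windows. By Lemma~\ref{nf} this alters their coordinates by $O(\eta^{100})$.

We now solve each equation for one unknown. Every error term below is a definite continuous function of $(X_j,X_{j+1})$.

(1) \emph{Angles of the modes controlled in flight $j$.} The equation is
\[
\Theta_{i,j}=\pi n_{j,i}+\ph^-_{i,j+1}-\ph_{i,j}+O(\eta^7).
\]
The right side lies within $O_*(\rho)$ of $\pi n_{j,i}$ for guards, and within $2$ for the other modes.

(2) \emph{Energies of the modes controlled in both flights.} By Lemma~\ref{coll}(a), the equations for all these modes except the reference mode of flight $j$ are
\[
\K\ph_{j+1}=\log E_{j+1}-\log E_j+O_*(\eta\rho^2).
\]
By \eqref{target} and the choice of targets, the right side is $O_*(\eta\rho^2)$. Applying $\K^{-1}$ gives $\ph_{j+1}=O_*(\rho^2)$, which lies in the required range.

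(3) \emph{Angles of rising and falling modes within a waiting phase.} We write this equation for $\hat\ph_l$. During the flight, the controlled angles change by $\Theta_j-\pi n_j+O(\eta^7)$. So $\hat\ph_l$ increases by
\[
\Lambda_l(\Theta_j)-L_l(\Theta_j-\pi n_j)+O(\eta^6)=\Lambda_l(\pi n_j)+O_*(\eta^2),
\]
where we used Lemma~\ref{twist}(b). In the collision, $L_l\ph$ changes by $o(A_0\gamma_l)$. Lemma~\ref{coll}(b) therefore gives
\[
\hat\ph_{l,j}+\Lambda_l(\pi n_j)=F_l(\hat\ph_{l,j+1})+o(A_0\gamma_l),
\]
with the same multiple of $\pi$ subtracted as in \eqref{nominal}.

For a rising mode we solve for $\hat\ph_{l,j+1}$, and for a falling mode we solve for $\hat\ph_{l,j}$. The map $F_l^{-1}$ near $\pi/4$ and the map $F_l$ near $-\pi/4$ have Lipschitz constants at most $1-A_0\gamma_l/2$. Comparing with \eqref{nominal}, we see that the result deviates from the nominal angle by at most
\[
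\tfrac1{20}\bigl(1-\tfrac12A_0\gamma_l\bigr)+o(A_0\gamma_l)\le\tfrac1{20}.
\]

(4) \emph{Energies of these modes within a waiting phase.} The equation is
\[
\log E_{l,j+1}-\log E_{l,j}=A_0\gamma_l\,(\sin2\ph_{l,j+1}+o(1)).
\]
The sine is at least $0.9$ for a rising mode and at most $-0.9$ for a falling mode. We solve for $E_{l,j}$ in the first case and for $E_{l,j+1}$ in the second. The result satisfies \eqref{tiny}.

(5) \emph{Changes between phases.} At the end of a waiting phase, the two equations for a rising mode give
\[
\ph_{l,j+1}=\hat\ph_{l,j}+\Lambda_l(\pi n_j)+o(1),\qquad \log E_{l,j}=\log e_*+o(1).
\]
Here we again compare the angles $\hat\ph_l$ and use \eqref{target}. At the end of a transfer, the energy equation for a mode that starts to fall gives $\log E_{l,j+1}=\log e_*+o(1)$. Its angle equation was used in (1). All these values lie in the required ranges.

(6) \emph{Modes that are passive in at least one of the two flights.} Given the coefficient $c(t)$ of each segment, the equation is linear and invertible in that mode. If the mode has not yet entered the window in flight $j$, we solve for its coordinate at $X_j$. If it has left the window in flight $j+1$, we solve for its coordinate at $X_{j+1}$. The result lies in the required disc, by the definition of the radii.

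\medskip\noindent\emph{Existence of a fixed point}\\
Every matching equation has been used once, and every unknown that was not fixed has been solved for once. The right sides thus define a continuous map of $\mathcal X$ into itself. By the Schauder--Tychonoff theorem, it has a fixed point.

At this point $X_j^{\rm end}$ and $X_{j+1}^-$ agree in all coordinates except possibly $E_o$. Both have the energy $h$, so they agree in $E_o$ as well. Angles were compared modulo $\pi$, so the two states differ at most by the signs of some modes. Changing these signs successively, we join all segments into one smooth solution of \eqref{modes}.

\medskip\noindent\emph{Blow-up}\\
In the original time, stage $g$ lasts at most $C_\delta N_02^g/(k_0R^g)$. Since $R>2$, the sum $T_*$ of these durations is finite. Throughout stage $g$, generations $g$ and $g+1$ together satisfy $\sum|z_k|^2\ge\eps/2$ in the original variables. Their wave numbers are at least $k_0R^g/2$, which tends to infinity. This proves (ii) and (iii).
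\end{proof}

\section{Extensions and conclusions}\label{sec:out}

\paragraph*{Other laws and domains}
The set $\mathcal V$ is open. If it contains a law with $m'>0$, then it also contains a polynomial law with $m'>0$ on $[0,\infty)$, as one sees by approximating $\sqrt{m'}$ by polynomials. So analyticity of the law does not prevent blow-up.

The proof uses the wave numbers only to approximate $k_0R^g\xi_i$ with a small relative error. By Weyl's law, the square roots of the Dirichlet eigenvalues of any smooth bounded domain do this equally well. Hence Theorem~\ref{thm} holds for $u_{tt}=m(\int|\nabla u|^2)\Delta u$ on such a domain, in every dimension.

By \eqref{radii}, the coefficients of our initial data are bounded by $C\exp(-k^\vartheta)$ for some small $\vartheta>0$. The data therefore lie in a Gevrey class. This is consistent with global existence for quasi-analytic data \cite{N}.

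\paragraph*{Connections between single modes}
For an increasing law, a single-mode oscillation $q(t)$ is linearly stable against every lower mode. To see this, normalize its wave number to one. Let $q$ have its maximum at $0$ and its next zero at $\tau$. A mode of relative wave number $\gamma$ obeys Hill's equation $\ddot v+\gamma^2c(t)v=0$, where $c=m(q^2)$ is even, has period $2\tau$, and decreases on $[0,\tau]$.

The first two antiperiodic eigenvalues come from two mixed problems on $[0,\tau]$. The problem $\dot v(0)=v(\tau)=0$ has the lowest eigenvalue $\gamma=1$, with eigenfunction $q$. The problem $v(0)=\dot v(\tau)=0$ has an increasing first eigenfunction. Reflecting this function increases $\int cv^2$ and gives a test function for the first problem, so its eigenvalue is at least $1$.

Thus all $\gamma\in(0,1)$ lie in a stability band, and no orbit can converge exponentially to a single mode while draining a lower one. This is why our cascade keeps many modes active at all times.

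\paragraph*{Open questions}
Theorem~\ref{thm} rules out a global existence theorem for smooth data on any nonempty open set of laws. It does not decide the question for a prescribed law such as $m(\sigma)=1+\sigma$, because the small step in \eqref{law} is essential to the steering. It also produces special initial data, and it does not say whether blow-up occurs for an open set of them.

\begin{thebibliography}{99}
\bibitem{AKN} V.~I. Arnold, V.~V. Kozlov, A.~I. Neishtadt, \emph{Mathematical Aspects of Classical and Celestial Mechanics}, 3rd ed., Springer, 2006.
\bibitem{AP} A.~Arosio, S.~Panizzi, On the well-posedness of the Kirchhoff string, Trans. Amer. Math. Soc. 348 (1996).
\bibitem{AA} S.~Aubry, G.~Abramovici, Chaotic trajectories in the standard map. The concept of anti-integrability, Physica D 43 (1990).
\bibitem{BGGH} P.~Baldi, F.~Giuliani, M.~Guardia, E.~Haus, Effective chaos for the Kirchhoff equation on tori, preprint, 2023.
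\bibitem{BH} P.~Baldi, E.~Haus, On the existence time for the Kirchhoff equation with periodic boundary conditions, Nonlinearity 33 (2020).
\bibitem{Be} S.~Bernstein, Sur une classe d'\'equations fonctionnelles aux d\'eriv\'ees partielles, Izv. Akad. Nauk SSSR Ser. Mat. 4 (1940).
\bibitem{BM} S.~V. Bolotin, R.~S. MacKay, Periodic and chaotic trajectories of the second species for the $n$-centre problem, Celestial Mech. Dynam. Astronom. 77 (2000).
\bibitem{Ca} J.~W.~S. Cassels, \emph{An Introduction to Diophantine Approximation}, Cambridge University Press, 1957.
\bibitem{CKSTT} J.~Colliander, M.~Keel, G.~Staffilani, H.~Takaoka, T.~Tao, Transfer of energy to high frequencies in the cubic defocusing nonlinear Schr\"odinger equation, Invent. Math. 181 (2010).
\bibitem{CDS} F.~Colombini, E.~De~Giorgi, S.~Spagnolo, Sur les \'equations hyperboliques avec des coefficients qui ne d\'ependent que du temps, Ann. Scuola Norm. Sup. Pisa 6 (1979).
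\bibitem{GG} M.~Ghisi, M.~Gobbino, A road map to the blow-up for a Kirchhoff equation with external force, preprint, 2023.
\bibitem{GH} J.~M. Greenberg, S.~C. Hu, The initial-value problem for a stretched string, Quart. Appl. Math. 38 (1980).
\bibitem{K} G.~Kirchhoff, \emph{Vorlesungen \"uber mathematische Physik: Mechanik}, Teubner, 1876.
\bibitem{Ma} R.~Manfrin, On the global solvability of Kirchhoff equation for non-analytic initial data, J. Differential Equations 211 (2005).
\bibitem{MS} J.-P. Marco, D.~Sauzin, Stability and instability for Gevrey quasi-convex near-integrable Hamiltonian systems, Publ. Math. IH\'ES 96 (2002).
\bibitem{N} K.~Nishihara, On a global solution of some quasilinear hyperbolic equation, Tokyo J. Math. 7 (1984).
\bibitem{P} S.~I. Pohozaev, On a quasilinear hyperbolic Kirchhoff equation, Differentsial'nye Uravneniya 21 (1985).
\bibitem{S} J.~Sieber, Longtime behavior of coupled wave equations for semiconductor lasers, arXiv:1308.2060.
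\end{thebibliography}
\end{document}
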